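\documentclass[a4paper,11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{times,amsmath,amssymb,amsthm,enumerate,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{remark}[lemma]{Remark}

\newcommand{\cO}{\mathcal O}
\newcommand{\cL}{\mathcal L}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cE}{\mathcal E}
\newcommand{\bE}{\mathbf E}
\newcommand{\bbE}{\mathbb E}
\newcommand{\bbR}{\mathbb R}
\newcommand{\ind}{\mathbf 1}
\newcommand{\gep}{\varepsilon}
\newcommand{\dd}{\,\mathrm d}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\gap}{gap}

\begin{document}

\title{The slowest posets for local sampling of linear extensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
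The linear extensions of a partial order on $n$ elements index the simplices that make up its order polytope. They can be sampled by local moves in two standard ways: with the Gibbs sampler on the polytope, or with the Karzanov--Khachiyan chain, which exchanges adjacent incomparable elements. We determine the slowest posets for both. For the Gibbs sampler, the total order has the smallest spectral gap and, at every time, the largest distance to equilibrium from the maximal configuration; every poset mixes in $O(n^3\log n)$ updates. For the Karzanov--Khachiyan chain, every poset mixes in $(1+o(1))\pi^{-2}n^3\log n$ steps. This improves Wilson's bound by a factor $4$ and is optimal: every poset made of two unrelated parts of size proportional to $n$ exhibits cutoff at that time.

\medskip\noindent
{\bf MSC 2020 subject classifications}: Primary 60J27; Secondary 06A07, 60J25.\\
{\bf Keywords}: {\it Mixing time; Cutoff; Linear extensions; Order polytope; Censoring; Logarithmic Sobolev inequality.}
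\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Sampling a uniform linear extension of a finite partial order is one of the oldest test cases for Markov chain Monte Carlo. Polynomial bounds have been available for a long time. For the local chains, however, sharp asymptotics are known only for a few very symmetric posets, and it is natural to ask whether a less regular poset can be slower than these. We study this question for the two standard local dynamics.

The first one is the Gibbs sampler on the order polytope, which is used for exact sampling through monotone coupling from the past \cite{CRS09,Hub14}. Huber \cite{Hub14} analysed it for posets of height two with bounded degrees. For the total order it is the adjacent walk on the simplex, whose spectral gap and cutoff were obtained by Caputo, Labb\'e and Lacoin \cite{CLL20}. For a general poset we are aware only of the polynomial bounds that hold for coordinate hit-and-run in an arbitrary convex body; see e.g.\ \cite{LV23,NS22}.

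The second one is the chain of Karzanov and Khachiyan \cite{KK91}. Building on the work of Bubley and Dyer \cite{BD99}, Wilson \cite{Wil04} proved that it mixes in $(4+o(1))\pi^{-2}n^3\log n$ steps on every poset with $n$ elements. For the antichain it is the adjacent transposition shuffle, which has cutoff at $\pi^{-2}n^3\log n$ by a theorem of Lacoin \cite{Lac16}. The worst case over all posets was thus left undetermined within a factor $4$.

We show that these two solved examples are extremal: the total order for the first dynamics, and the antichain for the second.

\subsection{The Gibbs sampler: model and results}
Let $(P,\prec)$ be a poset with $n\ge2$ elements. Its order polytope is
$$\cO_P:=\{x\in[0,1]^P:\ x_a\le x_b\text{ whenever }a\prec b\},$$
and $\pi_P$ denotes the uniform distribution on $\cO_P$. Given the other coordinates, $x_a$ ranges over the interval $I_a(x)=[x_a^-,x_a^+]$, where
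$$x_a^-:=\max(\{0\}\cup\{x_b:b\prec a\}),\qquad x_a^+:=\min(\{1\}\cup\{x_b:b\succ a\}).$$
In the Gibbs sampler each $x_a$ is resampled at rate $1$, uniformly in $I_a(x)$. The generator is $\cG=\sum_a(Q_a-1)$, where $Q_af=\pi_P[f\,|\,x_b,\,b\ne a]$. We write $S_t=e^{t\cG}$ for the semigroup, $X^x(t)$ for the process started from $x$ and $S^x_t$ for its law. The maximal and minimal configurations are $\wedge\equiv1$ and $\vee\equiv0$. The mixing time is
$$t^{\rm G}_P(\gep):=\inf\Big\{t\ge0:\ \sup_x\|S_t^x-\pi_P\|_{TV}<\gep\Big\}.$$

When $P$ is totally ordered, $\cO_P$ is the simplex $\Delta:=\{0\le y_1\le\dots\le y_n\le1\}$, and we write $\bar S_t$, $\bar\pi$ and $Y(t)$ for the semigroup, the equilibrium and the process. By \cite{CLL20}, the spectral gap is then
$$\lambda_n:=1-\cos\Big(\frac{\pi}{n+1}\Big),$$
and the mixing time is asymptotic to $\pi^{-2}n^2\log n$.

\begin{proposition}\label{prop:gap}
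For every poset with $n$ elements, the spectral gap of the Gibbs sampler is at least $\lambda_n$.
\end{proposition}

\begin{theorem}\label{th:gibbs}
Let $P$ be a poset with $n$ elements.
\begin{enumerate}[(i)]
\item For all $t\ge0$, \ $\|S_t^\wedge-\pi_P\|_{TV}\le\|\bar S_t^\wedge-\bar\pi\|_{TV}$.
\item For every $\gep\in(0,1)$, \ $t_P^{\rm G}(\gep)\le(6+o(1))\,\pi^{-2}n^2\log n$, uniformly in $P$.
\item Monotone coupling from the past returns an exactly uniform linear extension of $P$ after $O(n^3\log n)$ updates in expectation.
\end{enumerate}
\end{theorem}

The total order shows that Proposition \ref{prop:gap} and (i) are sharp, and that (ii) has the right order.

\subsection{The Karzanov--Khachiyan chain}
Let $\cL_P$ be the set of linear extensions, that is, of the listings $w=(w_1,\dots,w_n)$ of $P$ such that $w_i\prec w_j$ implies $i<j$. For $1\le k\le n-1$, let $w\tau_k$ be obtained from $w$ by exchanging $w_k$ and $w_{k+1}$ if they are incomparable, and set $w\tau_k=w$ otherwise. Each $\tau_k$ is an involution of $\cL_P$. The Karzanov--Khachiyan chain applies each $\tau_k$ at rate $1$. It is irreducible and reversible for the uniform distribution, with generator and Dirichlet form
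$$\cK g=\sum_{k=1}^{n-1}(g\circ\tau_k-g),\qquad \cE(g)=\frac12\sum_{k=1}^{n-1}\|g\circ\tau_k-g\|^2 .$$
For functions on $\cL_P$, the norm $\|\cdot\|$, the scalar product $\langle\cdot,\cdot\rangle$ and the entropy $\Ent$ refer to the uniform distribution. The total variation mixing time from the worst initial condition is denoted by $t^{\rm K}_P(\gep)$. We say that $P$ \emph{splits} into $P_1$ and $P_2$ if these sets partition $P$ and no element of $P_1$ is comparable to an element of $P_2$.

\begin{theorem}\label{th:kk}
For every $\gep\in(0,1)$ there exists $C_\gep$ such that every poset with $n$ elements satisfies
\begin{equation}\label{eq:ub}
t^{\rm K}_P(\gep)\le\frac{n^2}{2\pi^2}\log n+C_\gep n^2 .
\end{equation}
If $P$ splits into two parts, the smaller of which has $k\geq 1$ elements, then
\begin{equation}\label{eq:lb}
t^{\rm K}_P(\gep)\ge\frac{n^2}{2\pi^2}\log k-C_\gep n^2 .
\end{equation}
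\end{theorem}

In particular
$$\max_{|P|=n}t_P^{\rm K}(\gep)=\frac{n^2}{2\pi^2}\log n+O_\gep(n^2).$$
Moreover, if $k\ge cn$ there is cutoff with a window $O(n^2)$, whatever the structure of the two parts. The upper bound rests on the following inequality.

\begin{theorem}\label{th:lsi}
There is an absolute constant $C$ such that for every poset with $n$ elements and every $g:\cL_P\to\bbR$,
$$\Ent(g^2)\le\big(1+Cn^{-1/10}\big)\,\frac{2n^2}{\pi^2}\,\cE(g).$$
\end{theorem}

The leading constant is optimal for every disconnected poset, since $-\cK$ then has the eigenvalue $2-2\cos(\pi/n)$; see Section \ref{sec:lower}.

\subsection{Discrete time and other distances}
In the discrete time version studied in \cite{Wil04}, a step consists in choosing $k$ uniformly and applying $\tau_k$ with probability $1/2$.

\begin{corollary}\label{cor:disc}
Fix $\delta>0$. As $n\to\infty$, uniformly in the poset and in the initial condition:
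\begin{enumerate}[(i)]
\item the $L^2$ distance to equilibrium tends to $0$ at time $(1+\delta)\frac{n^2}{2\pi^2}\log n$, and the separation distance tends to $0$ at twice that time;
\item the discrete time chain is mixed after $(1+\delta)\pi^{-2}n^3\log n$ steps.
\end{enumerate}
If $P$ splits into two parts of size $n^{1-o(1)}$, the discrete time chain has cutoff at $\pi^{-2}n^3\log n$.
\end{corollary}

\begin{remark}
Two questions are left open. For the Gibbs sampler we obtain the sharp constant from the extremal initial conditions only, and we expect that $6$ can be replaced by $1$ in Theorem \ref{th:gibbs}(ii). For the Karzanov--Khachiyan chain the upper bound holds for all posets, but we do not prove cutoff for connected posets, which may mix faster.
\end{remark}

\subsection{Comments on the proofs and related work}
The polytope $\cO_P$ is a union of copies of $\Delta$, one for each linear extension. Both proofs compare the dynamics with what happens inside a single copy.

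\medskip
For the Gibbs sampler we use the strategy of \cite{CLL20}. There, the dynamics preserves the order and the expected area between two configurations follows a heat equation, which fixes the exact rate of convergence. A censoring inequality turns monotonicity into total variation bounds, and a merging argument going back to Randall and Winkler \cite{RW05} completes the coupling. On a general order polytope the heat equation is lost, because $x_a^\pm$ are not linear. We recover it by censoring every move that changes the ranking of the coordinates, which leaves exactly the adjacent walk. This censoring depends on the configuration and is therefore not covered by the inequality of Peres and Winkler \cite{PW13}. We justify it by comparing the two generators on increasing functions, in the spirit of Fill and Kahn \cite{FK13}.

\medskip
For the Karzanov--Khachiyan chain on a general poset we know of no monotone structure that could replace the one used in \cite{Lac16}, and the $\tau_k$ need not satisfy the braid relations \cite{AST17}. Recent cutoff results for adjacent transpositions \cite{Def26,TY26} concern the full symmetric group. We view a move of the chain as the crossing of a face of $\Delta$, and integrate by parts along the resampling intervals of the adjacent walk. This yields a discrete version of the HWI inequality of Otto and Villani \cite{OV00}, by the transport method of Cordero-Erausquin \cite{CE02}. A displacement field $u$ produces a flux $u_a-u_b$ through the face where $a$ and $b$ are exchanged, and the bound $(u_a-u_b)^2\le2u_a^2+2u_b^2$ would lose a factor $2$. The main new step, Lemma \ref{lem:flux}, avoids this loss. It shows that, on every poset, the displacements of neighbouring elements are essentially non-negatively correlated.

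\medskip
The closest recent work is that of Wang \cite{Wan26}. He proves that the non-local random-to-random chain of \cite{AST17} mixes in $O(n\log n)$ steps, by factorizing the entropy along reflected coordinate paths in $\cO_P$. His sampler uses $O(n^2\log n)$ operations and is faster than the two dynamics studied here. Lemma \ref{lem:clsi} below follows from his factorization, and the proof we include is his argument. Applied directly on $\cL_P$, the factorization gives Theorem \ref{th:lsi} only with an extra factor $2$, because each move belongs to two paths.

\section{Preliminaries}
The letter $C$ denotes absolute constants whose value may change from line to line.

\subsection{Cutting the polytope into simplices}
For $w\in\cL_P$ and $y\in\Delta$, let $x(w,y)\in\cO_P$ be defined by $x_{w_k}=y_k$. Up to a null set this is a bijection, and $y=y(x)$ is the increasing rearrangement of $x$. Under $\pi_P$, the variables $w$ and $y$ are independent and uniform \cite{Sta86}.

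Set $y_0=0$ and $y_{n+1}=1$. We write $\bE$ for the uniform average over $\Delta$ and, for $0\le k\le n$, we write $\bE_k$ for the uniform average over the face $\{y_k=y_{k+1}\}$. The variable $\ell=y_{k+m}-y_k$ has law ${\rm Beta}(m,n+1-m)$, so that
\begin{equation}\label{eq:beta}
\bE[\ell^{-1}]=\frac n{m-1}\quad(m\ge2),\qquad \bE[\ell^{-2}]=\frac{n(n-1)}{(m-1)(m-2)}\quad(m\ge3).
\end{equation}
Let $G=(G_1,\dots,G_n)$ be a smooth vector field on $\Delta$, and put $G_0=G_{n+1}=0$. Integrating $\partial_kG_k$ over $y_k\in[y_{k-1},y_{k+1}]$, and recalling that the simplices of dimension $n$ and $n-1$ have volume $1/n!$ and $1/(n-1)!$, we get
\begin{equation}\label{eq:ibp}
\bE[\dv G]=n\sum_{k=0}^n\bE_k[G_k-G_{k+1}].
\end{equation}

\subsection{Monotone grand coupling}
Attach to each $a\in P$ a Poisson clock of rate $1$, and to each ring an independent uniform variable $\omega\in[0,1]$. At such a ring, replace $x_a$ by $(1-\omega)x_a^-+\omega x_a^+$. This constructs all the processes $X^x$ on one probability space. The maps $x\mapsto x_a^\pm$ are increasing for the coordinatewise order and $1$-Lipschitz for $\|\cdot\|_\infty$. Hence the coupling preserves the order and never increases the $\|\cdot\|_\infty$ distance. In particular, $S_t$ maps increasing functions to increasing functions.

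\subsection{Transport maps}
For a probability measure $\mu$ on $\cO_P$, let $H(\mu)$ be its relative entropy with respect to $\pi_P$. Let $W_2$ be the quadratic Wasserstein distance for the Euclidean norm. We call $\mu$ \emph{regular} if its density is bounded above and below by positive constants. A map $T$ is \emph{admissible} if $T=\nabla\varphi$, where $\varphi$ is smooth with positive definite Hessian in a neighbourhood of $\cO_P$, and if $T(\cO_P)\subset\cO_P$.

\begin{lemma}\label{lem:brenier}
If $\mu$ and $\nu$ are regular, there are admissible maps $T^j$ such that
$$\lim_j\int|T^j(x)-x|^2\dd\mu=W_2^2(\mu,\nu),\qquad \liminf_j\int\log\det\nabla T^j\dd\mu\ge H(\mu)-H(\nu).$$
\end{lemma}

\begin{proof}
Let $f,f'$ be the two densities. By the theorems of Brenier and McCann \cite[Theorems 2.12 and 4.8]{Vil03}, there is a convex function $\varphi$ whose gradient transports $\mu$ optimally to $\nu$. Its Alexandrov Hessian $A$ satisfies $f=f'(\nabla\varphi)\det A$ almost everywhere on $\cO_P$. Hence
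$$\int\log\det A\dd\mu=H(\mu)-H(\nu).$$
Replacing $\varphi$ by $\sup_{z\in\cO_P}\{x\cdot z-\varphi^*(z)\}$, we may assume that it is finite on $\bbR^P$ and that all its subgradients lie in $\cO_P$.

Let $\chi_\delta$ be a mollifier and $\theta\in(0,1)$. Since $\cO_P$ is convex, the map $T=\theta x+(1-\theta)\nabla(\varphi*\chi_\delta)$ is admissible. In the order of symmetric matrices $\nabla^2(\varphi*\chi_\delta)\ge A*\chi_\delta$, and the right hand side tends to $A$ almost everywhere as $\delta\to0$. Also $\log\det\nabla T\ge n\log\theta$. Fatou's lemma gives
$$\liminf_{\delta\to0}\int\log\det\nabla T\dd\mu\ge n\log(1-\theta)+H(\mu)-H(\nu).$$
By dominated convergence the transport cost tends to $(1-\theta)^2W_2^2(\mu,\nu)$. We conclude by letting $\theta\to0$ along a diagonal sequence.
\end{proof}

\section{The Gibbs sampler: from the top down to equilibrium}\label{sec:gibbs}
In this section we prove Proposition \ref{prop:gap} and Theorem \ref{th:gibbs}. We write $(\cdot,\cdot)$ for the scalar product of $L^2(\pi_P)$.

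\subsection{Censoring the changes of rank}
\begin{lemma}\label{lem:censor}
If $F$ is bounded and increasing on $\Delta$, and $g$ is bounded and increasing on $\cO_P$, then for all $t\ge0$
$$(F\circ y,\,S_tg)\le((\bar S_tF)\circ y,\,g).$$
\end{lemma}

\begin{proof}
The values $x_b$, $b\ne a$, cut $I_a(x)$ into subintervals. Let $\tilde Q_a$ be the operator that resamples $x_a$ uniformly in the subinterval containing it. It is the conditional expectation given the other coordinates and the rank of $x_a$. In the coordinates $(w,y)$, the generator $\tilde\cG=\sum_a(\tilde Q_a-1)$ leaves $w$ fixed and acts on $y$ as the adjacent walk. Therefore
$$f_s:=e^{s\tilde\cG}(F\circ y)=(\bar S_sF)\circ y .$$
This function is increasing on $\cO_P$, because $\bar S_sF$ and the rearrangement $x\mapsto y(x)$ are increasing. The function $g_s:=S_{t-s}g$ is increasing as well.

The operators $Q_a$ and $\tilde Q_a$ are orthogonal projections, and $Q_a\tilde Q_a=Q_a$. It follows that
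$$\frac{\rm d}{{\rm d}s}(f_s,g_s)=\sum_a(f_s,(\tilde Q_a-Q_a)g_s)=\sum_a\pi_P\Big[{\rm Cov}\big(\tilde Q_af_s,\tilde Q_ag_s\,\big|\,x_b,\,b\ne a\big)\Big].$$
When the other coordinates are fixed, $\tilde Q_af_s$ and $\tilde Q_ag_s$ are non-decreasing functions of the real variable $x_a$. Each covariance is thus non-negative, and $(f_0,g_0)\le(f_t,g_t)$.
\end{proof}

\subsection{The maximal initial condition and the spectral gap}
The mass at $\wedge$ has no density, so we approximate it. Let $F_\delta$ be the probability density on $\Delta$, with respect to $\bar\pi$, proportional to $\ind\{y_1\ge1-\delta\}$. It is increasing. Let $\mu_t^\delta$ be the law at time $t$ of the Gibbs sampler started from the density $F_\delta\circ y$, and let $\bar\mu_t^\delta$ be the law of the adjacent walk started from $F_\delta$. By reversibility their densities are $S_t(F_\delta\circ y)$ and $\bar S_tF_\delta$, both increasing. The grand coupling shows that $\mu_t^\delta\to S_t^\wedge$ weakly as $\delta\to0$, and that $\bar\mu_t^\delta$ is stochastically below $\bar S_t^\wedge$.

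\begin{proof}[Proof of Theorem \ref{th:gibbs}(i)]
The set $A=\{S_t(F_\delta\circ y)>1\}$ is increasing. By Lemma \ref{lem:censor},
$$\|\mu_t^\delta-\pi_P\|_{TV}=(F_\delta\circ y,S_t\ind_A)-\pi_P(A)\le((\bar S_tF_\delta-1)\circ y,\ind_A)\le\|\bar\mu_t^\delta-\bar\pi\|_{TV}.$$
The set $\bar A=\{\bar S_tF_\delta>1\}$ is also increasing, so the right hand side equals
$$\bar\mu_t^\delta(\bar A)-\bar\pi(\bar A)\le\bar S_t^\wedge(\bar A)-\bar\pi(\bar A)\le\|\bar S_t^\wedge-\bar\pi\|_{TV}.$$
Now let $\delta\to0$ and use the weak lower semicontinuity of the total variation distance.
\end{proof}

\begin{lemma}\label{lem:area}
Under the grand coupling, $\bbE\,\|X^\wedge(t)-X^\vee(t)\|_1\le n\,e^{-\lambda_nt}$.
\end{lemma}

\begin{proof}
Apply Lemma \ref{lem:censor} to $F_\delta$ and $g=\sum_ax_a=\sum_ky_k$, and let $\delta\to0$. This gives
$$\bbE\sum_aX_a^\wedge(t)\le\bbE\sum_kY_k^\wedge(t).$$
The map $x\mapsto1-x$ exchanges $P$ with its dual, so the reverse inequality holds for the processes started from $\vee$. The expected area is therefore at most $\sum_kh_k(t)$, where $h_k(t)=\bbE[Y_k^\wedge(t)-Y_k^\vee(t)]$. These functions solve
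$$\partial_th_k=\tfrac12(h_{k-1}+h_{k+1})-h_k,\qquad h_0=h_{n+1}=0,$$
with $h_k(0)=1$ for $1\le k\le n$. The slowest mode of this equation decays at rate $\lambda_n$. Hence $\sum_kh_k(t)\le\sqrt n\,\|h(t)\|_2\le ne^{-\lambda_nt}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:gap}]
Let $g$ be Lipschitz with $\pi_P(g)=0$. Every trajectory lies between the two extremal ones, so Lemma \ref{lem:area} gives $\|S_tg\|_\infty\le C_ge^{-\lambda_nt}$. The spectral measure of $g$ for $-\cG$ is thus supported in $[\lambda_n,\infty)$. Such functions are dense among the centered functions of $L^2(\pi_P)$.
\end{proof}

\subsection{Arbitrary initial conditions and exact sampling}
\begin{proof}[Proof of Theorem \ref{th:gibbs}(ii)]
Set
$$t_1=3\lambda_n^{-1}(\log n+\log\log n),\qquad s=2\log n,\qquad\eta=(n\log n)^{-2}.$$
Run $X=X^x$ and a stationary process $Z$ under the grand coupling up to time $t_1$. By Lemma \ref{lem:area}, we have $\|X(t_1)-Z(t_1)\|_\infty\le\eta$ except with probability $1/\log n$.

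During $[t_1,t_1+s]$ keep the same clocks, but couple the two new values maximally at each update. As long as all these updates succeed, the distance remains at most $\eta$. The endpoints of $I_a(X)$ and $I_a(Z)$ then differ by at most $\eta$, so an update of $a$ fails with probability at most $2\eta/|I_a(Z)|$. If $a$ has rank $k$, the interval $I_a$ contains $[y_{k-1},y_{k+1}]$. Since $w$ and $y$ are independent, \eqref{eq:beta} gives $\pi_P[1/|I_a|]\le n$. As $Z$ is stationary, a first failure occurs with probability at most $2\eta n^2s=4/\log n$.

Finally, all coordinates are updated during $[t_1,t_1+s]$ except with probability $ne^{-s}=1/n$. Thus $X(t_1+s)=Z(t_1+s)$ with probability $1-o(1)$, and $t_1+s\sim6\pi^{-2}n^2\log n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:gibbs}(iii)]
Let $Z$ be the stationary process on $(-\infty,0]$. Start $X^\vee$ and $X^\wedge$ at time $-t$ with the same updates, so that $Z_a(0)\in[X_a^\vee(0),X_a^\wedge(0)]$ for every $a$. The algorithm doubles $t$ until these $n$ intervals are disjoint. It then outputs their order, which is the order of $Z(0)$ and hence is exactly uniform.

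Two of the intervals can meet only if one of them is longer than $\eta$, or if two coordinates of $Z(0)$ are within $2\eta$ of each other. For every $\eta>0$, this has probability at most $ne^{-\lambda_nt}/\eta+2n^2\eta$. Choosing $\eta=n^{-1/2}e^{-\lambda_nt/2}$ gives the bound $3n^{3/2}e^{-\lambda_nt/2}$. The final value of $t$ therefore has expectation $O(n^2\log n)$, and updates occur at rate $n$.
\end{proof}

\section{The Karzanov--Khachiyan chain: lower bound}\label{sec:lower}
We prove \eqref{eq:lb} by Wilson's method \cite{Wil04}. Suppose that $P$ splits into $P_1$ and $P_2$, with $|P_1|=k\le n/2$. The positions occupied by $P_1$ perform the symmetric simple exclusion process on a segment. Consequently
$$F(w):=\sum_{i=1}^n\cos\Big(\frac{\pi(i-1/2)}n\Big)\ind\{w_i\in P_1\}$$
satisfies $\cK F=-\gamma_nF$, where $\gamma_n=2-2\cos(\pi/n)\in[8/n^2,\pi^2/n^2]$.

Start the chain from a linear extension which lists $P_1$ first. The initial value of $F$ is
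$$\frac{\sin(\pi k/n)}{2\sin(\pi/2n)}\ge\frac{2k}\pi .$$
At most $2k$ of the moves change $F$, each by at most $\pi/n$. The variance $\sigma^2(t)$ of $F$ at time $t$ thus satisfies $(\sigma^2)'\le-2\gamma_n\sigma^2+2k\pi^2/n^2$. It follows that $\sigma^2(t)\le2k$ at all times, and also at equilibrium, where $F$ is centered.

Chebyshev's inequality, applied under both laws to the event $\{F\ge\frac k\pi e^{-\gamma_nt}\}$, shows that the total variation distance at time $t$ is at least $1-4\pi^2e^{2\gamma_nt}/k$. This implies \eqref{eq:lb}. \qed

\section{The Karzanov--Khachiyan chain: upper bound}\label{sec:upper}

\subsection{Decomposition of the proof}
Given $g:\cL_P\to(0,\infty)$ with $\|g\|=1$, let $\mu_g$ be the measure on $\cO_P$ whose density at $x(w,y)$ is $g(w)^2$. It is regular, and $H(\mu_g)=\Ent(g^2)$. We need two ingredients. The first is a sharp inequality on the polytope.

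\begin{lemma}\label{lem:clsi}
For every $G\in H^1(\cO_P)$,
$$\Ent_{\pi_P}(G^2)\le\frac2{\pi^2}\int|\nabla G|^2\dd\pi_P .$$
\end{lemma}

The second one says that $4n^2\cE(g)$ can play the role of the Fisher information of $\mu_g$, although the density of $\mu_g$ is discontinuous.

\begin{proposition}\label{prop:hwi}
There are absolute constants $C_0$ and $n_0$ such that the following holds with $\delta_n=C_0n^{-1/10}$. For every poset with $n\ge n_0$ elements, every $g$ as above, every regular $\nu$ and every $t\ge\delta_n$,
$$H(\mu_g)-H(\nu)\le(1+\delta_n)\Big(2tn^2\cE(g)+\frac{W_2^2(\mu_g,\nu)}{2t}\Big).$$
\end{proposition}

We first deduce the main results. There are finitely many posets of each size, so we may assume that $n$ is large.

\begin{proof}[Proof of Theorem \ref{th:lsi}]
It suffices to consider $g>0$ with $\|g\|=1$. Let $\mu_s$ be the Neumann heat flow on the convex set $\cO_P$ started from $\mu_g$. Denote its density by $F_s$, and put $\mathcal I_s=4\int|\nabla\sqrt{F_s}|^2\dd\pi_P$. We use three standard facts; see \cite[Sections 4 and 6]{AGS14}. The measures $\mu_s$ are regular, by the maximum principle, and
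$$h:=H(\mu_g)-H(\mu_t)=\int_0^t\mathcal I_s\dd s,\qquad W_2^2(\mu_g,\mu_t)\le t\int_0^t\mathcal I_s\dd s=th .$$
Lemma \ref{lem:clsi} gives $\mathcal I_s\ge2\pi^2H(\mu_s)$, whence $h\ge(1-e^{-2\pi^2t})\Ent(g^2)$. On the other hand, Proposition \ref{prop:hwi} with $t=\delta_n$ and $\nu=\mu_t$ gives $h\le(1+\delta_n)(2tn^2\cE(g)+h/2)$. Therefore
$$\Ent(g^2)\le\frac{1+\delta_n}{1-\delta_n}\cdot\frac{4\delta_n}{1-e^{-2\pi^2\delta_n}}\,n^2\cE(g)\le(1+C\delta_n)\frac{2n^2}{\pi^2}\cE(g).\qedhere$$
\end{proof}

\begin{proof}[Proof of \eqref{eq:ub}]
Let $g_s^2$ be the density of the chain at time $s>0$, and set $\mathsf H(s)=\Ent(g_s^2)$. We may assume that $\mathsf H(s)>0$. The inequality $(a^2-b^2)\log(a^2/b^2)\ge4(a-b)^2$ gives $\mathsf H'(s)\le-4\cE(g_s)$.

We first reduce the entropy to $O(n)$. Since $\mathsf H(s)\le\log n!\le n\log n$, the choice $t=2n/\mathsf H(s)$ satisfies $t\ge\delta_n$. Apply Proposition \ref{prop:hwi} with $\nu=\pi_P$, using $W_2^2\le n$ and $\delta_n\le1$. We find $\mathsf H(s)^2\le16n^3\cE(g_s)$. Thus $\mathsf H'\le-\mathsf H^2/(4n^3)$, and $\mathsf H(n^2)\le4n$.

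From time $n^2$ onwards, Theorem \ref{th:lsi} yields
$$\mathsf H(n^2+s)\le4n\exp\Big(-\frac{2\pi^2s}{(1+Cn^{-1/10})n^2}\Big).$$
The bound \eqref{eq:ub} follows from Pinsker's inequality, because $n^{-1/10}\log n$ is bounded.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:disc}]
Suppose that a reversible chain with uniform equilibrium on $N\ge3$ states satisfies $\alpha\Ent(g^2)\le\cE(g)$. By \cite[Theorem 3.7]{DSC96}, its $L^2$ distance at time $\frac1{4\alpha}\log\log N+\frac c{2\alpha}$ is at most $e^{1-c}$. For $N\le2$ the spectral gap, which is at least $2\alpha$, suffices. Here $N\le n!$, so Theorem \ref{th:lsi} gives the first claim of (i). The second follows because the $L^\infty$ distance at time $2t$ is the square of the worst $L^2$ distance at time $t$.

The discrete time chain has transition matrix $1+\cK/(2n-2)$, whose spectrum is non-negative. Its $L^2$ distance after $j$ steps is therefore at most that of the continuous time chain at time $j/(2n-2)$. This proves (ii).

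If $P$ splits, the positions of the smaller part follow the lattice path chain of \cite[Section 3]{Wil04}. That chain is shown there to need $(1-o(1))\pi^{-2}n^3\log k$ steps when $k\to\infty$, which gives the matching lower bound.
\end{proof}

\subsection{The inequality on the polytope}
\begin{proof}[Proof of Lemma \ref{lem:clsi}]
We follow the argument of \cite{Wan26}. By density we may take $G$ smooth and positive, with $\pi_P(G^2)=1$.

Let $w$ be uniform in $\cL_P$. Independently, let $z_1<\dots<z_{n-1}$ be uniform order statistics, and set $z_0=0$, $z_n=1$. Put $w^j=w\tau_1\cdots\tau_{j-1}$. For $s\in[z_{j-1},z_j)$ define
$$\xi(s)=x\big(w^j,(z_1,\dots,z_{j-1},s,z_j,\dots,z_{n-1})\big),\qquad a(s)=w^j_j .$$
The path $\xi$ is continuous, and it moves at unit speed along the coordinate $a(s)$. At $s=z_j$ the element $a(s)$ either stays the same or is replaced by a larger element of $P$. Since each $w^j$ is uniform, every bounded measurable function $\phi$ satisfies
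\begin{equation}\label{eq:lines}
\sum_{a\in P}\int\phi(x,a)\dd\pi_P=n\,\bbE\int_0^1\phi(\xi(s),a(s))\dd s .
\end{equation}

Let $T$ be admissible. The function $s\mapsto T_{a(s)}(\xi(s))$ takes values in $[0,1]$, and its jumps are upwards because $T(\cO_P)\subset\cO_P$. Between jumps its derivative is $p(s):=\partial_{a(s)}T_{a(s)}(\xi(s))>0$. Hence $\int_0^1p\le1$, and Jensen's inequality gives
$$\int_0^1(G\circ\xi)^2\log p\dd s\le\Ent_{[0,1]}\big((G\circ\xi)^2\big)\le\frac2{\pi^2}\int_0^1\big|(G\circ\xi)'\big|^2\dd s .$$
The last step is the sharp logarithmic Sobolev inequality of the unit interval, which follows by reflection from that of the circle \cite{Wei80,EY87}. Using Hadamard's inequality and then \eqref{eq:lines} twice, we obtain
$$\int G^2\log\det\nabla T\dd\pi_P\le\sum_a\int G^2\log\partial_aT_a\dd\pi_P\le\frac2{\pi^2}\int|\nabla G|^2\dd\pi_P .$$
We conclude by Lemma \ref{lem:brenier}, with $\mu=G^2\pi_P$ and $\nu=\pi_P$.
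\end{proof}

\subsection{The flux through the faces}\label{sec:flux}
We turn to Proposition \ref{prop:hwi}. Fix $g$ and an admissible map $T$. In the copy of $\Delta$ indexed by $w$, the displacement of the particle of rank $j$ is
$$v_j(w,y):=T_{w_j}(x(w,y))-y_j\in[-1,1].$$
The matrix $M=(\partial v_j/\partial y_i)_{i,j}$ is symmetric, with eigenvalues larger than $-1$. Set
$$\Psi(M):=\tr M-\log\det(1+M)\ge0 .$$
Averaging over $y$ produces functions of $w$:
$$V_j:=\bE[v_j],\qquad V_{kj}:=\bE_k[v_j],\qquad J_k:=V_{kk}-V_{k,k+1}\quad(1\le k\le n-1).$$
Let $\sigma_k$ be the transposition of $k$ and $k+1$. The faces are of three kinds.
\begin{itemize}
\item If $w_k$ and $w_{k+1}$ are incomparable, then $x(w,y)=x(w\tau_k,y)$ on the face $\{y_k=y_{k+1}\}$. Hence $V_{k,\sigma_k(j)}(w\tau_k)=V_{kj}(w)$ for all $j$, and $J_k(w\tau_k)=-J_k(w)$. We set $b_k(w)=0$.
\item If $w_k\prec w_{k+1}$, then $w\tau_k=w$ and $T_{w_k}\le T_{w_{k+1}}$. Hence $b_k(w):=-J_k(w)$ belongs to $[0,1]$.
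\item On the two outer faces, $V_{01}\ge0$ and $b_n:=-V_{nn}\in[0,1]$.
\end{itemize}
In particular, for $1\le k\le n-1$ and all $j$,
\begin{equation}\label{eq:match}
|V_{k,\sigma_k(j)}\circ\tau_k-V_{kj}|\le b_k .
\end{equation}
We introduce the non-negative quantities
\begin{gather*}
\Gamma:=\langle g^2,\bE|v|^2\rangle=\int|T(x)-x|^2\dd\mu_g,\qquad\Theta:=\langle g^2,\bE\Psi(M)\rangle,\\
B:=\sum_{k=1}^n\langle g^2,b_k\rangle,\qquad\Sigma:=\sum_{k=1}^{n-1}\|gJ_k\|^2 .
\end{gather*}
The next lemma bounds the squared flux $\Sigma$ by essentially twice the transport cost.

\begin{lemma}\label{lem:flux}
Let $r,m$ be integers with $2\le r\le m$ and $3\le m\le n/2$. Then
$$\Sigma\le2\Gamma+C\Big(\frac\Gamma r+r^4\,\Xi\Big),\qquad\text{where}\quad\Xi:=\cE(g)+B+\frac\Gamma m+\frac mn\Theta .$$
\end{lemma}

\begin{proof}[Proof of Proposition \ref{prop:hwi}]
By \eqref{eq:ibp} and $V_{01}\ge0$,
$$\bE[\tr M]\le n\sum_{k=1}^{n-1}J_k-nb_n .$$
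For $k\le n-1$, the function $J_k+b_k$ changes sign under $\tau_k$, so it is orthogonal to $g\cdot(g\circ\tau_k)$. Moreover $g=g\circ\tau_k$ wherever $b_k\ne0$. Consequently
$$\langle g^2,J_k\rangle=\langle g-g\circ\tau_k,\,gJ_k\rangle-\langle g^2,b_k\rangle .$$
Since $\log\det\nabla T=\tr M-\Psi(M)$, the Cauchy--Schwarz inequality yields, for every $t>0$,
\begin{equation}\label{eq:main}
\begin{split}
\int\log\det\nabla T\dd\mu_g&\le n\sqrt{2\cE(g)\Sigma}-nB-\Theta\\
&\le2tn^2\cE(g)+\frac\Sigma{4t}-nB-\Theta .
\end{split}
\end{equation}

Now use Lemma \ref{lem:flux} with $r=\lfloor n^{1/10}\rfloor$ and $m=r^5$. We have $r^4\le n/r$, $r^4/m=1/r$ and $r^4m/n\le1/r$. Hence, for a large enough $C_0\ge1$,
$$\Sigma\le2\Gamma+\delta_n\big(\Gamma+\Theta+nB+n\cE(g)\big).$$
For $t\ge\delta_n$, the terms in $\Theta$ and $nB$ are absorbed by the negative terms in \eqref{eq:main}. The term in $n\cE(g)$ contributes at most $n\cE(g)/4\le2\delta_ntn^2\cE(g)$. We arrive at
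$$\int\log\det\nabla T\dd\mu_g\le(1+\delta_n)\Big(2tn^2\cE(g)+\frac\Gamma{2t}\Big).$$
This holds for every admissible $T$, and Lemma \ref{lem:brenier} completes the proof.
\end{proof}

\subsection{From the faces to the interior}
To prove Lemma \ref{lem:flux}, we first show that averages over faces are close to averages over $\Delta$. Put $R_{kj}:=V_{kj}-V_j$.

\begin{lemma}\label{lem:trace}
With $r,m$ as in Lemma \ref{lem:flux}, for every $w\in\cL_P$,
$$\sum_{k=1}^n\ \sum_{j:\,|j-k|\le r}R_{kj}^2\le Cr\Big(\frac1m\bE|v|^2+\frac mn\bE\Psi(M)\Big).$$
\end{lemma}

\begin{proof}
Suppose first that $k\le n/2$. Let $\ell=y_{k+m}-y_k$, and define a vector field $\zeta$ by
$$\zeta_i=\frac{y_{k+m}-y_i}\ell\quad\text{for }k<i<k+m,\qquad\zeta_i=0\quad\text{otherwise}.$$
Then $0\le\zeta_i\le1$ and $\dv\zeta=-(m-1)/\ell$. On the face $\{y_i=y_{i+1}\}$, the difference $\zeta_i-\zeta_{i+1}$ equals $-1$ if $i=k$ and $0$ otherwise. We apply \eqref{eq:ibp} to $v_j\zeta$. The singularity at $\ell=0$ is harmless, since the integrations are performed at fixed $\ell$ and $1/\ell$ is integrable. The result is
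$$V_{kj}=\bE[\rho\,v_j]-\frac1n\bE\sum_i\zeta_iM_{ij},\qquad\rho:=\frac{m-1}{n\ell}.$$
For $k>n/2$ we take instead $\ell=y_{k+1}-y_{k+1-m}$, and $\zeta_i=(y_i-y_{k+1-m})/\ell$ for $k+1-m<i\le k$. This gives the same formula with a plus sign in front of the last term.

By \eqref{eq:beta}, $\rho$ has mean $1$ and variance at most $1/(m-2)$. Thus, for $|j-k|\le r$,
\begin{equation}\label{eq:R}
|R_{kj}|\le\sqrt{\frac{\bE[v_j^2]}{m-2}}+\frac1n\bE\sum_{i:\,|i-j|\le2m}|M_{ij}| .
\end{equation}

Write $M=M'+M''$, where $M''$ is the part of the spectral decomposition corresponding to the eigenvalues larger than $1$. The function $s-\log(1+s)$ is at least $s^2/4$ on $(-1,1]$ and at least $s/4$ on $[1,\infty)$. Hence
$$\sum_{i,j}(M'_{ij})^2+\tr M''\le4\Psi(M).$$
Let $p_j$ and $q_j$ denote the last term of \eqref{eq:R}, with $M$ replaced by $M'$ and by $M''$ respectively. We bound $p_j$ by Cauchy--Schwarz. For $q_j$ we use $|M''_{ij}|\le(M''_{ii}+M''_{jj})/2$, which holds because $M''$ is positive semidefinite. This gives
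$$\sum_jp_j^2\le\frac{Cm}{n^2}\bE\Psi(M),\qquad\sum_jq_j\le\frac{Cm}n\bE\Psi(M).$$
Since $|R_{kj}|\le2$, we may replace $q_j$ by $\min(q_j,2)$ in the bound on $|R_{kj}|$. Therefore
$$R_{kj}^2\le3\Big(\frac{\bE[v_j^2]}{m-2}+p_j^2+2q_j\Big).$$
Each $j$ occurs for at most $2r+1$ values of $k$, and the lemma follows.
\end{proof}

\subsection{Proof of Lemma \ref{lem:flux}}
Set $U_j=gV_j$ for $1\le j\le n$, and $U_j=0$ for all other integers $j$. Define
$$c_d:=\sum_j\langle U_j,U_{j+d}\rangle .$$
By Jensen's inequality $c_0\le\Gamma$. Our goal is to show that $c_1$ cannot be very negative. Sums over $k,j$ below are restricted to $|j-k|\le r$. Multiplying Lemma \ref{lem:trace} by $g^2$ and averaging over $w$, we get
\begin{equation}\label{eq:gR}
\sum_{k,j}\|gR_{kj}\|^2\le Cr\,\Xi .
\end{equation}

\medskip\noindent
{\bf Step 1: $U$ is almost invariant under nearby moves.}
For $k\le n-1$, let
$$D_{kj}:=U_{\sigma_k(j)}\circ\tau_k-U_j .$$
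Write $U_j=gV_{kj}-gR_{kj}$, and similarly for $U_{\sigma_k(j)}$. Using \eqref{eq:match}, the bound $|V_{kj}|\le1$ and the fact that $\tau_k$ preserves the uniform distribution, we obtain
$$\|D_{kj}\|\le\|g\circ\tau_k-g\|+\|gb_k\|+\|gR_{k,\sigma_k(j)}\|+\|gR_{kj}\| .$$
Note also that $b_k^2\le b_k$, and that $U_n=-gb_n-gR_{nn}$. Together with \eqref{eq:gR}, this gives
\begin{equation}\label{eq:D}
\sum_{k,j}\|D_{kj}\|^2+\|U_n\|^2\le Cr\,\Xi .
\end{equation}

\medskip\noindent
{\bf Step 2: $c_d$ hardly depends on $d\geq1$.}
Let $1\le d<r$ and $k=j+d\le n-1$. Then $\sigma_k(j)=j$ and $\sigma_k(k)=k+1$, so that
$$\langle U_j,U_{k+1}\rangle=\langle U_j\circ\tau_k,U_{k+1}\circ\tau_k\rangle=\langle U_j,U_k\rangle+\langle U_j,D_{kk}\rangle+\langle D_{kj},U_{k+1}\circ\tau_k\rangle .$$
Sum over $1\le j\le n-d-1$. The left hand side sums to $c_{d+1}$, and the first term on the right sums to $c_d-\langle U_{n-d},U_n\rangle$. By Cauchy--Schwarz and \eqref{eq:D}, $|c_{d+1}-c_d|\le C\sqrt{r\,\Gamma\,\Xi}$. Hence
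$$|c_d-c_1|\le Cr^{3/2}\sqrt{\Gamma\,\Xi}\le C\Big(\frac\Gamma r+r^4\,\Xi\Big),\qquad1\le d\le r .$$

\medskip\noindent
{\bf Step 3: positivity.}
We have
$$0\le\sum_{j\in\mathbb Z}\|U_{j+1}+\dots+U_{j+r}\|^2=rc_0+2\sum_{d=1}^{r-1}(r-d)c_d .$$
The coefficients in the last sum add up to $r(r-1)$. By Step 2 and $c_0\le\Gamma$, it follows that $c_1\ge-C(\Gamma/r+r^4\Xi)$. Therefore
$$\sum_{k=1}^{n-1}\|U_k-U_{k+1}\|^2\le2c_0-2c_1\le2\Gamma+C\Big(\frac\Gamma r+r^4\,\Xi\Big).$$
Finally, $gJ_k=(U_k-U_{k+1})+g(R_{kk}-R_{k,k+1})$. The inequality $(a+b)^2\le(1+1/r)a^2+(1+r)b^2$ and \eqref{eq:gR} now give the asserted bound on $\Sigma$. \qed

\end{document}
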